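\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\done}{\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\par\bigskip\noindent\textbf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\begin{document}

\begin{center}
\Large The Cameron--Erd\H{o}s Problem for Cap Sets
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
A \textit{cap set} is a subset of $\F_3^n$ which contains no line. Let $r(n)$ be the size of the largest one. We show that the number of cap sets is $2^{O(r(n))}$ for all $n$, but that it is not $2^{(1+o(1))r(n)}$. This answers the cap set version of a question of Cameron and Erd\H{o}s. We also determine up to a constant factor, in terms of the function $r$, the size of the largest cap set inside a random subset of $\F_3^n$ of any density. Apart from the negative one, these results extend to longer progressions and to corners.
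\end{abstract}

\head{1. Introduction.} Let $q$ be a prime and let $3\le k\le q$. Call a subset of $\F_q^n$ \textit{free} if it contains no arithmetic progression of $k$ distinct terms. When $q=k=3$ the free sets are the cap sets. Write $r(n)$ for the size of the largest free set and $f(n)$ for the number of free sets. Since subsets of free sets are free, we have
\[ 2^{r(n)}\;\le\; f(n)\;\le\; 2^{O(nr(n))}.\]
Cameron and Erd\H{o}s \cite{CE} asked the following question for progression-free subsets of $\{1,\dots,N\}$. We consider it in vector spaces.

\begin{question}\label{qu}
How does $f(n)$ compare with $2^{r(n)}$? In particular, is it true that $f(n)=2^{(1+o(1))r(n)}$?
\end{question}

In the integers the evidence points to a positive answer. Balogh, Liu and Sharifzadeh \cite{BLS} proved that the logarithm of the count is within a constant factor of the extremal size for infinitely many $N$. Recently P.~Morris, Ortega and Ru\'e \cite{MOR} proved this for all $N$, and obtained the factor $1+o(1)$ for infinitely many $N$ when $k\ge5$. Their theorems assume a lower bound of Behrend type, that is, free sets of size $N^{1-o(1)}$. There are no such cap sets: using the method of Croot, Lev and Pach \cite{CLP}, Ellenberg and Gijswijt \cite{EG} showed that
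\begin{equation}\label{eg} r(n)\;=\;O(2.756^n)\qquad\mbox{when } q=k=3.\end{equation}

Although even the exponential growth rate of $r(n)$ is unknown, Question \ref{qu} can be answered for cap sets. In the three theorems below, constants depend only on $q$ and $k$.

\begin{theorem}\label{count}
\emph{(i)} For all $q$, $k$ and $n$ we have $f(n)=2^{O(r(n))}$.\\
\emph{(ii)} If $q=k=3$ then $f(n)\ge 2^{1.01r(n)}$ for a set of $n$ of lower density at least $1/40$.
\end{theorem}

A closely related problem is to find the size $\alpha(R)$ of the largest free subset of a $p$-random set $R$, in which each point is included independently with probability $p$. In the integers, the threshold beyond which $\alpha(R)=o(|R|)$ was found by Kohayakawa, {\L}uczak and R\"odl \cite{KLR} for $k=3$, and by Conlon and Gowers \cite{CG} and Schacht \cite{Sch} in general. Pohoata and Roche-Newton \cite{PR} studied the quantitative problem in $\F_q^n$ for $k=3$. Writing the Ellenberg--Gijswijt bound as $q^{(1-c_q)n}$, they proved that for $p\ge q^{-n/2}$ one has
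\[ \alpha(R)\;\le\; pq^n\,(p^2q^n)^{-c_q}\,q^{o(n)}\]
with high probability. We find the order of magnitude of $\alpha(R)$ for all $p$ and $k$. For $0\le j\le n$ put
\begin{equation}\label{st} s_j\;=\;q^j\,r(n-j),\qquad t_j\;=\;q^{-j/(k-1)}s_j.\end{equation}

\begin{theorem}\label{random}
There are constants $c,C>0$ with the following property. Let $p=p(n)\in(0,1]$ satisfy $pq^n\to\infty$, and let $j$ be the smaller of $n$ and $\lfloor(k-1)\log_q(1/p)\rfloor$. Then, with probability tending to $1$, a $p$-random set $R\subseteq\F_q^n$ satisfies
\[ c\,ps_j\;\le\;\alpha(R)\;\le\;C\,ps_j.\]
\end{theorem}

Thus for $p\ge3^{-n/2}$ the largest cap set in $R$ has, up to a constant factor, the same relative density as the largest cap set in a whole space with about $p^23^n$ points. Our last theorem counts the free sets of each size. Let $f(n,m)$ be the number of them with $m$ elements.

\begin{theorem}\label{size}
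There are constants $c,C>0$ with the following property. Let $1\le m\le r(n)$, and let $j$ be the largest index for which $t_j\ge m$. Then
\[ (cs_j/m)^m\;\le\; f(n,m)\;\le\;(Cs_j/m)^m.\]
\end{theorem}

\head{2. A plan for counting free sets.} It takes little extra work to treat more general patterns, and from now on we do so. Let $q$ be a prime power, let $U$ be a vector space of dimension $d\ge 1$ over $\F_q$, and put $Q=|U|=q^d$. Let $k\ge3$ and fix a non-empty family $\Pi$ of $k$-element subsets of $U$. For $u\in U$ and $y\in\F_q^n$ write $uy=(y_1u,\dots,y_nu)\in U^n$. A \textit{copy} is a set of the form
\[ x+Py\;=\;\{x+uy\;:\;u\in P\},\qquad x\in U^n,\quad P\in\Pi,\quad y\in\F_q^n\setminus\{0\}.\]
A subset of $U^n$ is \textit{free} if it contains no copy. We recover progressions by taking $U=\F_q$ and $\Pi=\{\{0,\dots,k-1\}\}$. Taking all triples in $\F_q$ gives affine caps, and taking $U=\F_q^2$ with the single pattern $\{(0,0),(1,0),(0,1)\}$ gives corner-free sets.

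Define $r(n)$, $f(n)$, $f(n,m)$ and $\alpha(R)$ as before, with $r(0)=1$. Put $\theta=q^{1/(k-1)}$ and, extending \eqref{st}, put
\[ s_j\;=\;Q^jr(n-j),\qquad t_j\;=\;\theta^{-j}s_j.\]
We prove Theorems \ref{count}(i), \ref{random} and \ref{size} in this generality, the hypothesis in Theorem \ref{random} now being $pQ^n\to\infty$. Constants may depend on $q$, $U$ and $\Pi$, and on nothing else.

For $X\subseteq U^n$ let $e(X)$ be the number of copies in $X$, and let
\[ Z(X,\lambda)\;=\;\sum_{A\subseteq X,\ A\ \mathrm{free}}\lambda^{|A|}.\]
All of our upper bounds come from one estimate.

\begin{proposition}\label{main}
For $0\le j\le n$ we have $\log Z(U^n,\theta^{-j})=O(t_j)$.
\end{proposition}

The case $j=0$ is Theorem \ref{count}(i). The argument has two parts.

\medskip\noindent Part I. In \S3 we build free sets fibre by fibre over a free set of lower dimension. This supplies all the lower bounds. Combined with an algebraic example in bounded dimension, it also shows that the numbers $t_j$ decay geometrically, uniformly in $n$. This decay takes the place of a Behrend-type hypothesis.

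\medskip\noindent Part II. In \S4 we show that if $X$ has size about $4s_i$, then its free subsets can be confined to sets smaller than $X$ by a constant factor, once $O(t_i)$ of their elements have been specified. We repeat this until the size falls below $4s_j$. By Part I the total cost is comparable to that of the last step. This way of iterating the container lemma goes back to R.~Morris and Saxton \cite{MS}. It was applied to unknown extremal functions by Ferber, McKinley and Samotij \cite{FMS} and in \cite{MOR}.

\medskip\noindent Theorems \ref{random} and \ref{size} are then deduced in \S5.

\head{3. Fibred sets. The growth of $r(n)$.} We start by counting the copies through given points. Put $K=k^2|\Pi|$. If two distinct points are to be $x+uy$ and $x+u'y$, then $u$ and $u'$ determine $y$ and $x$. Hence two distinct points lie in at most $K$ copies. Similarly, a point of $U^j$ lies in at most $Kq^j$ copies.

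\begin{lemma}\label{fibre}
Let $B\subseteq U^a$ be free. Then every copy in $B\times U^b$ lies in a single fibre $\{z\}\times U^b$, and corresponds to a copy in $U^b$. Consequently
\[ r(a+b)\;\ge\; r(a)r(b)\qquad\mbox{and}\qquad f(a+b)\;\ge\; f(b)^{r(a)}.\]
\end{lemma}
\pf Let $x+Py$ be such a copy, and write $y=(y',y'')\in\F_q^a\times\F_q^b$. If $y'\neq0$ then the projection to $U^a$ is a copy inside $B$, which is impossible. So $y'=0$, which proves the first statement. For the second, take $|B|=r(a)$ and choose an arbitrary free set in each fibre.\done

Lifting an extremal example in this way is the idea by which Saxton and Thomason \cite{ST} found many Sidon sets, and R.~Morris and Saxton \cite{MS} many $C_6$-free graphs. It succeeds for cap sets because $\log_27$ is a little larger than the constant in \eqref{eg}.

\medskip\noindent\textbf{Proof of Theorem \ref{count}(ii).} Here $r(1)=2$ and $f(1)=7$, so Lemma \ref{fibre} gives $r(n)\ge2r(n-1)$ and $f(n)\ge7^{r(n-1)}$. Let $E$ be the set of $n\ge1$ for which $r(n)\le2.779\,r(n-1)$. Since $\log_27>2.807>1.01\times2.779$, every $n\in E$ satisfies $f(n)\ge2^{1.01r(n)}$. If $E$ has $w$ elements up to $n$ then $r(n)\ge2^w\,2.779^{\,n-w}$. Comparing this with \eqref{eg}, we get
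\[ w\;\ge\;\frac{\log(2.779/2.756)}{\log(2.779/2)}\,n-O(1).\]
The coefficient of $n$ is $0.0252\ldots$, which exceeds $1/40$.\done

We return to general patterns, and write $\delta(n)=r(n)/Q^n$. Cutting $U^{n+1}$ into $Q$ translates of $U^n$ shows that $\delta$ is non-increasing. By Lemma \ref{fibre} we have $\delta(a+b)\ge\delta(a)\delta(b)$. Random selection and deletion give $\delta(n)\gg q^{-n/(k-1)}$, and we need to beat this exponent. For this we use the graph of a norm form. This is a standard construction, which for $k=3$ is the elliptic quadric; compare Lin and Wolf \cite{LW}.

\begin{lemma}\label{norm}
For every $i\ge0$ we have $\delta(i)\ge Q^{-1}q^{-i/k}$.
\end{lemma}
\pf Identify $U$, as a vector space over $\F_q$, with the field $F=\F_Q$. Identify $F^{k-1}$ with the extension of $F$ of degree $k-1$, let $N:F^{k-1}\to F$ be the norm, and let $\Gamma\subseteq F^k$ be the graph of $N$.

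We claim that an $F$-line $\{(z+tv,a+tb):t\in F\}$ meets $\Gamma$ in at most $k-1$ points. If $v=0$ it meets $\Gamma$ once. Otherwise $N(z+tv)-a-tb$ is a polynomial in $t$ of degree $k-1\ge2$, with leading coefficient $N(v)\ne0$, and the claim follows.

Let $e_1,\dots,e_{dk}$ be a basis of $F^k$ over $\F_q$, and define the surjective linear map $\phi:U^{dk}\to F^k$ by $\phi(x)=\sum_l x_le_l$. Then
\[\phi(x+uy)\;=\;\phi(x)+u\sum_l y_le_l,\]
and the last sum is non-zero when $y\in\F_q^{dk}$ is non-zero. So $\phi$ sends each copy to $k$ distinct points of an $F$-line. It follows that $\phi^{-1}(\Gamma)$ is free, whence $\delta(dk)\ge1/Q$. Finally, with $h=\lceil i/(dk)\rceil$, we have
\[ \delta(i)\;\ge\;\delta(hdk)\;\ge\; Q^{-h}\;\ge\; Q^{-1}q^{-i/k},\]
as required.\done

Put $\rho=q^{-1/(k(k-1))}$, so that $\rho<1$.

\begin{proposition}\label{decay}
The numbers $s_j$ and $t_j$ have the following properties:\\
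\emph{(i)} $s_0=t_0=r(n)$, $s_n=Q^n$, and $t_j\ge1$ for all $j$;\\
\emph{(ii)} $s_j\le s_{j+1}\le Qs_j$ for $0\le j<n$;\\
\emph{(iii)} $t_i\le Q\rho^{\,i-j}\,t_j$ for $0\le j\le i\le n$;\\
\emph{(iv)} for each $j$ there is a set $Y_j\subseteq U^n$ with $|Y_j|=s_j$ and $e(Y_j)\le Kq^js_j$.
\end{proposition}
\pf Part (i) is clear, as $\theta<Q$. Since $s_j=Q^n\delta(n-j)$, for $j\le i$ we have
\[ 1\;\le\;\frac{s_i}{s_j}\;=\;\frac{\delta(n-i)}{\delta(n-j)}\;\le\;\frac1{\delta(i-j)}.\]
This gives (ii) because $\delta(1)\ge1/Q$. It gives (iii) by Lemma \ref{norm}, because $q^{1/k}/\theta=\rho$. For (iv) take $Y_j=B\times U^j$, where $B$ is a largest free subset of $U^{n-j}$. By Lemma \ref{fibre} each point of $Y_j$ lies in at most $Kq^j$ copies inside $Y_j$.\done

\head{4. Containers for free sets.} The set $Y_j$ has $s_j$ points and $O(q^j)$ copies per point. We first show that any set twice as large has $\gg q^j$ copies per point. The proof is the averaging argument of Varnavides \cite{Var}, carried out over random subspaces as in Fox and Lov\'asz \cite{FL}. We may assume that $n\ge1$.

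\begin{lemma}\label{super}
For $X\subseteq U^n$ and $0\le j\le n$ we have $e(X)\ge q^j(|X|-s_j)$.
\end{lemma}
\pf Let $W$ be a uniformly random subspace of $\F_q^n$ of dimension $n-j$, and let $UW\subseteq U^n$ be the span of the vectors $uy$ with $u\in U$ and $y\in W$. If $w_1,\dots,w_{n-j}$ is a basis of $W$, then $(u_l)\mapsto\sum_l u_lw_l$ is an isomorphism from $U^{n-j}$ to $UW$ which takes copies to copies. Let $T$ be a uniformly random coset of $UW$. Free subsets of $T$ have at most $r(n-j)$ elements, so by deleting a point from each copy we see that
\begin{equation}\label{local} e(X\cap T)\;\ge\;|X\cap T|-r(n-j).\end{equation}

Suppose that a copy $x+Py$ lies in $T$. Then $uy\in UW$ for some $u\ne0$. Applying to each coordinate a linear functional on $U$ which sends $u$ to $1$, we find that $y\in W$. This event has probability $(q^{n-j}-1)/(q^n-1)\le q^{-j}$. Given $W$, any fixed point lies in $T$ with probability $Q^{-j}$. Hence each copy lies in $T$ with probability at most $q^{-j}Q^{-j}$. Taking expectations in \eqref{local} gives
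\[ q^{-j}Q^{-j}e(X)\;\ge\; Q^{-j}|X|-r(n-j),\]
which is the lemma.\done

\begin{lemma}\label{balanced}
If $|X|\ge4s_j$, there is a family $H$ of at least $q^j|X|/(2k)$ copies in $X$ such that no point lies in more than $q^j$ of them.
\end{lemma}
\pf Let $H$ be maximal subject to the condition on degrees. If at least half of the points of $X$ have degree exactly $q^j$ then we are done. Otherwise the set $X'$ of points of smaller degree has $|X'|\ge|X|/2$. By maximality $H$ contains every copy in $X'$. By Lemma \ref{super} there are at least $q^j(|X|/2-s_j)\ge q^j|X|/4$ of these.\done

We use the hypergraph container lemma of Balogh, Morris and Samotij \cite[Proposition 3.1]{BMS}; see also Saxton and Thomason \cite{ST}. Here $\Delta_\ell(H)$ is the largest number of edges of $H$ containing a given set of $\ell$ vertices.

\begin{lemma}[Balogh, Morris, Samotij]\label{bms}
For every $k$ and every $L>0$ there is $\epsilon\in(0,1)$ with the following property. Let $H$ be a $k$-uniform hypergraph with $v$ vertices and $e>0$ edges, let $\tau\in(0,1)$, and suppose that
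\[\Delta_\ell(H)\;\le\; L\tau^{\ell-1}e/v\qquad(1\le\ell\le k).\]
Then there is a family $\mathcal S$ of vertex sets of size at most $(k-1)\lceil\tau v\rceil$, and for each $S\in\mathcal S$ a vertex set $X_S$ of size at most $(1-\epsilon)v$, such that every independent set $A$ satisfies $S\subseteq A\subseteq S\cup X_S$ for some $S\in\mathcal S$.
\end{lemma}

From now on $\epsilon$ is the constant corresponding to $L=k2^kK$. The next lemma is one step of the iteration.

\begin{lemma}\label{step}
Let $0\le j\le i\le n$, and let $X\subseteq U^n$ satisfy $4s_i\le|X|\le4Qs_i$. Then there is a set $X'\subseteq X$ with $|X'|\le(1-\epsilon)|X|$ and
\[\log Z(X,\theta^{-j})\;\le\;\log Z(X',\theta^{-j})+O\big((1+i-j)\,t_i\big).\]
\end{lemma}
\pf Put $\lambda=\theta^{-j}$, $\mu=\theta^{-i}$ and $\tau=\mu/2$. Let $H$ be the hypergraph on $X$ given by Lemma \ref{balanced} with index $i$, so that $e/v\ge q^i/(2k)$. Then $\Delta_1(H)\le q^i\le Le/v$. For $2\le\ell\le k$ we have
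\[ L\tau^{\ell-1}e/v\;\ge\;\frac{L\tau^{k-1}q^i}{2k}\;=\;K\;\ge\;\Delta_\ell(H).\]
Thus Lemma \ref{bms} applies. Since $\tau|X|\ge2t_i\ge2$, each $S\in\mathcal S$ has at most $b=k\mu|X|$ elements.

A free set $A\subseteq X$ is independent in $H$. It is therefore the disjoint union of some $S\in\mathcal S$ and a free subset of $X_S$. Let $X'$ be whichever of the sets $X_S$ maximises $Z(X_S,\lambda)$. Then
\[ Z(X,\lambda)\;\le\; Z(X',\lambda)\sum_{S\in\mathcal S}\lambda^{|S|}.\]
As $\mu\le\lambda$, the sum is at most
\[(\lambda/\mu)^b\sum_{S\subseteq X}\mu^{|S|}\;\le\;\exp\Big(\mu|X|\big(1+k(i-j)\log\theta\big)\Big).\]
It remains to note that $\mu|X|\le4Qt_i$.\done

\noindent\textbf{Proof of Proposition \ref{main}.} If $X\subseteq U^n$ has at least $4s_j$ elements, define its \textit{level} to be the largest $i$ with $|X|\ge4s_i$. Then $j\le i<n$, because $s_n=Q^n$, and so $|X|<4s_{i+1}\le4Qs_i$. Hence Lemma \ref{step} applies to $X$ with this $i$.

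Starting from $U^n$, apply that lemma repeatedly until we reach a set $X^*$ with fewer than $4s_j$ elements. Each step multiplies the size by at most $1-\epsilon$, so at most $1+\epsilon^{-1}\log Q$ steps are taken at any one level. At the end we have
\[ Z(X^*,\theta^{-j})\;\le\;(1+\theta^{-j})^{4s_j}\;\le\;\exp(4t_j).\]
Adding up the errors and using Proposition \ref{decay}(iii), we obtain
\[\log Z(U^n,\theta^{-j})\;\ll\;\sum_{i=j}^n(1+i-j)\,t_i\;\ll\; t_j\sum_{h\ge0}(1+h)\rho^h\;\ll\; t_j.\]
This proves the proposition, and with it Theorem \ref{count}(i).\done

\head{5. Random sets and sparse free sets.} The upper bounds in the remaining theorems come from Proposition \ref{main}, and the lower bounds from the sets $Y_j$. Put $\eta=1/(8K)$.

\medskip\noindent\textbf{Proof of Theorem \ref{random}.} The choice of $j$ ensures that $p\le\theta^{-j}$, and also that $p>\theta^{-j-1}$ unless $j=n$. We first show that $\E\,\alpha(R)$ has order $ps_j$.

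If $j=n$ then $\E\,\alpha(R)\le pQ^n=ps_j$. Suppose that $j<n$. The set $R$ has at least $2^{\alpha(R)}$ free subsets, and the expected number of its free subsets is $Z(U^n,p)$. By Jensen's inequality and Proposition \ref{main},
\[\E\,\alpha(R)\;\le\;\log_2Z(U^n,\theta^{-j})\;\ll\; t_j\;\le\;\theta ps_j.\]

In the other direction, form $R'$ by keeping each point of $R\cap Y_j$ independently with probability $\eta$. Deleting a point from each copy in $R'$ leaves a free set. Since $p^{k-1}q^j\le1$, Proposition \ref{decay}(iv) gives
\[\E\,\alpha(R)\;\ge\;\eta ps_j-(\eta p)^kKq^js_j\;\ge\;\eta ps_j(1-K\eta^{k-1})\;\ge\;\eta ps_j/2.\]

The difference $\alpha(R)-\alpha(R\setminus\{x\})$ is $0$ or $1$, and it is $0$ unless $x$ belongs to every largest free subset of $R$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} therefore gives
\[\mathrm{Var}\,\alpha(R)\;\le\;\E\sum_x\big(\alpha(R)-\alpha(R\setminus\{x\})\big)^2\;\le\;\E\,\alpha(R).\]
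By Chebyshev's inequality it now suffices to check that $ps_j\to\infty$. When $j=n$ this is our hypothesis. When $j<n$, Proposition \ref{decay}(iii) gives $ps_j\ge t_j/\theta\gg t_n=(Q/\theta)^n$, which tends to infinity.\done

\begin{lemma}\label{sparse}
If $1\le m\le\eta t_i$ then $f(n,m)\ge(s_i/8m)^m$.
\end{lemma}
\pf Write $s=s_i$, and note that $2m\le s$. The expected number of copies in a uniformly random $2m$-element subset of $Y_i$ is at most
\[ Kq^is\,(2m/s)^k\;=\;2mK\,(2m/t_i)^{k-1}\;\le\;4mK\eta\;=\;m/2.\]
So at least half of these subsets contain at most $m$ copies, and hence contain a free set of size $m$. Each such free set lies in $\binom{s-m}{m}$ of the subsets. Therefore
\[ f(n,m)\;\ge\;\frac12\binom{s}{2m}\Big/\binom{s-m}{m}\;=\;\frac12\binom sm\Big/\binom{2m}m\;\ge\;\Big(\frac{s}{8m}\Big)^m,\]
as claimed.\done

\noindent\textbf{Proof of Theorem \ref{size}.} If $j=n$ the upper bound follows from $f(n,m)\le\binom{s_n}{m}$. If $j<n$ then $m\le t_j\le\theta t_{j+1}<\theta m$, and Proposition \ref{main} gives
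\[ f(n,m)\;\le\;\theta^{jm}Z(U^n,\theta^{-j})\;=\;(s_j/t_j)^m\exp(O(t_j))\;\le\;(Cs_j/m)^m.\]

For the lower bound, fix a positive integer $h$ with $Q\rho^h\le\eta$. If $j\ge h$, put $i=j-h$. By Proposition \ref{decay} we have $m\le t_j\le\eta t_i$ and $s_i\ge Q^{-h}s_j$, so the bound follows from Lemma \ref{sparse}. If $j<h$ then $s_0\ge Q^{-h}s_j$, and a largest free set already has $\binom{s_0}{m}\ge(s_0/m)^m$ subsets of size $m$.\done

Proposition \ref{main} also gives the order of magnitude of a typical free set.

\begin{corollary}
There is $c>0$ such that, for large $n$, all but a proportion $2^{-r(n)/2}$ of the free sets have at least $c\,r(n)$ elements.
\end{corollary}
\pf By Propositions \ref{main} and \ref{decay}(iii), for any $j\le n$ the number of smaller free sets is at most
\[\theta^{jc\,r(n)}Z(U^n,\theta^{-j})\;\le\;\exp\Big(\big(jc\log\theta+O(\rho^j)\big)\,r(n)\Big).\]
Take $j$ to be a large constant, and then take $c$ small. The bound is then at most $2^{r(n)/2}$, whereas $f(n)\ge2^{r(n)}$.\done

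\head{Concluding remarks.} Theorem \ref{count}(ii) rests on the inequality $\log_27>2.756$, which is special to $\F_3$. We do not know whether $f(n)=2^{(1+o(1))r(n)}$ also fails for progressions over larger prime fields, nor whether the number of cap sets exceeds $2^{(1+c)r(n)}$ for all large $n$. Our results do not decide the original question of Cameron and Erd\H{o}s in the integers.

\end{document}
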